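# Negative energy and finite lifespan for the mass-critical NLS, with or without an inhomogeneity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $i\partial_tu+\Delta u+|x|^{-b}|u|^{(4-2b)/N}u=0$ in $H^1(\mathbb R^N)$. Cardoso and Farah proved that negative energy forces finite-time blow-up when $b>0$. We prove this for the classical equation $b=0$, in every dimension, with no assumption of symmetry, decay or size. The total lifespan is at most $C(M)/|E|$, where $M$ is the mass and $E$ the energy. For both $b=0$ and $b>0$ we then sharpen the inequality $E\ge0$ for global solutions to an identity. Every forward-global solution splits into a free wave and finitely many clusters with asymptotic velocities, and $E$ is exactly the kinetic energy of this motion.

## 1. Introduction

Let $N\ge1$, $0\le b<\min\{2,N\}$ and $\alpha=(4-2b)/N$. Consider
$$i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0,\qquad u(0)=u_0\in H^1(\mathbb R^N).\tag{1.1}$$
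The condition $b<N$ is needed for the energy to be finite on $H^1$. There is a unique maximal solution $u\in C((-T_-,T_+);H^1)$, and $\|\nabla u(t)\|_2\to\infty$ at any finite endpoint [2, 5]. The solution conserves
$$M=\int|u|^2,\qquad E=\frac12\int|\nabla u|^2-\frac1{\alpha+2}\int|x|^{-b}|u|^{\alpha+2}.$$

### Previous results

For $b>0$, Cardoso and Farah [1] proved that $E<0$ implies finite-time blow-up. Dinh [3] had treated radial data and $N=1$.

For $b=0$, this conclusion was known under an additional assumption:

- finite variance, $xu_0\in L^2$ (Glassey [6]);
- radial symmetry, or $N=1$ (Ogawa and Tsutsumi [14, 15]);
- partial symmetry with partial decay (Martel [10]);
- mass slightly above that of the ground state (Merle and Raphaël [12]).

For general data, only blow-up in finite *or infinite* time was known (Nawa [13]). The general case $b=0$, $N\ge2$ is stated as open in [1]. Yang [17] and Liu and Yang [9] recently solved the corresponding mass-supercritical problem for critical regularity $0<s_c\le1/2$. They use that the virial functional is at most $-c\|\nabla u(t)\|_2^2$. This is unavailable in the mass-critical case, where that functional is a multiple of $E$.

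### New results

**Theorem 1.** *Let $N\ge1$, $0\le b<\min\{2,N\}$ and $u_0\in H^1$. If $E<0$, the solution blows up in finite time in both directions, and*
$$T_++T_-\le\frac{C(N,b,M)}{|E|}.$$
*For $b=0$ one can take $C(N,0,M)=(2+M)^{C_N(1+M)}$.*

The new case is $b=0$. For $b>0$ the bound can also be extracted from the proof in [1]. The power of $|E|$ is forced by scaling, and standing waves show that $E=0$ cannot be allowed. For $b=0$, Galilean invariance lets one replace $E$ by $E-|P|^2/(2M)$, where $P=\operatorname{Im}\int\bar u\nabla u$.

Theorem 1 says that global solutions have $E\ge0$. The next theorem computes $E$, and so strengthens the theorem of [1] in its own range $b>0$ as well.

**Theorem 2.** *Let $N\ge1$, $0\le b<\min\{2,N\}$, $u_0\in H^1$, and suppose $T_+=\infty$. There are $u_+\in H^1$, an integer $n\ge0$, distinct velocities $c_1,\dots,c_n\in\mathbb R^N$ and masses $m_1,\dots,m_n>0$ such that*
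$$\lim_{t\to\infty}\int\varphi(x/t)\,|u(t)-e^{it\Delta}u_+|^2\,dx=\sum_{j=1}^nm_j\varphi(c_j)\tag{1.2}$$
*for every bounded continuous $\varphi$, and*
$$E=\frac12\|\nabla u_+\|_2^2+\frac18\sum_{j=1}^nm_j|c_j|^2.\tag{1.3}$$
*If $b=0$, then $n\le C_NM$. If $b>0$, the only possible velocity is $0$, so $E=\frac12\|\nabla u_+\|_2^2$. In that case, moreover, $\|u(t)-e^{it\Delta}u_+\|_{H^1(|x|>\delta t)}\to0$ for every $\delta>0$.*

In particular, a zero-energy solution either blows up in finite positive time or keeps asymptotically all its mass in $|x|=o(t)$. Unlike asymptotic decompositions such as Tao's [16] for supercritical powers, Theorem 2 assumes no uniform $H^1$ bound. Such a bound can fail for global solutions [11].

### Method and related work

Zhang [18] recently proved, for $b=0$, that the mass of an $H^1$ solution which blows up in finite time converges to an integrable density plus finitely many atoms. Kwak and Kwon [8] had treated radial solutions. Through the pseudoconformal transformation, Zhang's theorem gives (1.2) for $b=0$ and *finite-variance* data. It also gives a sharp lower bound on $m_j$ in that case, which we do not address. For general $H^1$ data the transformed solution has infinite kinetic energy, and that theorem does not apply.

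As in [18], we estimate the nonlinear error in the localized virial identity only after integrating in time, using Strichartz estimates and a subdivision of the time interval. Lemma 4.1(a) and Proposition 4.2 are versions of [18, Proposition 2.3 and Lemma 2.4], with constants independent of the positions of the centres. The one-centre estimate there could also be used for the qualitative part of Theorem 1. Section 6 adapts the strategy of [18] to infinite energy. No result of [18] is assumed.

There are two further ingredients. The first is a half-space Strichartz estimate with no derivative on its right-hand side, based on the incoming/outgoing splitting of Enss [4]. It can be applied to $\nabla u$, which leads to (1.3). The second is a penalized minimization over centres, scale and time, which gives the uniform lifespan bound.

## 2. Preliminaries

Put $p=2+4/N$, $p'=p/(p-1)$ and $L=i\partial_t+\Delta$. Write $B_a=B(0,a)$. For a real symmetric matrix $A$, write $A[\zeta]=\sum A_{jk}\zeta_j\bar\zeta_k$. In Sections 2–4, constants $C$ depend only on $N$ and $b$ unless indicated otherwise.

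We use the standard Strichartz estimates [2]. In particular, if $Lw=F+H$ on $J\times\mathbb R^N$ and $t_0\in J$, then
$$\|w\|_{C(J;L^2)}+\|w\|_{L^p(J\times\mathbb R^N)}\le C_0\big(\|w(t_0)\|_2+\|F\|_{L^{p'}}+\|H\|_{L^1L^2}\big).\tag{2.1}$$
The scaling $u\mapsto R^{N/2}u(R^2t,Rx)$ preserves (1.1), $M$, $\iint|u|^p$ and $\iint|\nabla u|^2$. Young's inequality gives
$$|x|^{-b}|u|^\alpha\le|u|^{p-2}+|x|^{-2}.\tag{2.2}$$

We also use the standard virial identities [1, 2], which express local conservation of mass and momentum. Let $\varphi$ be smooth and real with bounded derivatives of orders one to four, and radial if $b>0$. Put $\mathcal J_\varphi=2\operatorname{Im}\int\bar u\,\nabla\varphi\cdot\nabla u$. Then $\frac d{dt}\int\varphi|u|^2=\mathcal J_\varphi$ if $\varphi$ is bounded, and
$$\mathcal J_\varphi'=4\int\nabla^2\varphi[\nabla u]-\int\Delta^2\varphi\,|u|^2-\frac2{\alpha+2}\int\Big(\alpha\Delta\varphi+2b\frac{x\cdot\nabla\varphi}{|x|^2}\Big)\frac{|u|^{\alpha+2}}{|x|^b}.\tag{2.3}$$
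For $\varphi=|x|^2$ the right-hand side equals $16E$.

**Lemma 2.1.** *Let $k>0$ and let $S\ge0$ be bounded on $[a_1,a_2]$. Suppose $S(a+d)\le\frac12S(a)+Kd^{-k}$ whenever $a_1\le a<a+d\le a_2$. Then $S(a_2)\le C_kK(a_2-a_1)^{-k}$.*

*Proof.* Iterate along the points $a_1+(a_2-a_1)\theta^j$, where $\theta^k=3/4$, and sum the geometric series. ∎

## 3. Estimates in a half-space

For a unit vector $\omega$, let $\Pi_a=\{x:x\cdot\omega>a\}$. We enlarge $C_0=C_0(N)$ so that it serves in both (2.1) and the next lemma.

**Lemma 3.1.** *Let $0<d\le1$ and $J=[t_0,t_1]$ with $|J|\le1$. Suppose $Lw=F+H$ in $(t_0,t_1)\times\Pi_a$, with $F\in L^{p'}$ and $H\in L^1L^2$ there.*

*(a) If $w\in C(J;L^2(\Pi_a))$, then*
$$\begin{aligned}&\|w\|_{L^\infty(J;L^2(\Pi_{a+d}))}+\|w\|_{L^p(J\times\Pi_{a+d})}\\&\qquad\le C_0\big(\|w(t_0)\|_2+\|w(t_1)\|_2+d^{-3}\|w\|_{L^1L^2}+\|F\|_{L^{p'}}+\|H\|_{L^1L^2}\big),\end{aligned}$$
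*where the norms on the right are taken over $\Pi_a$.*

*(b) If $w:[t_0,t_1)\to L^2(\Pi_a)$ is bounded and continuous, then $w(t)$ converges in $L^2(\Pi_{a+d})$ as $t\uparrow t_1$.*

*Proof.* Rotate, translate and rescale so that $\omega=e_1$ and the two half-spaces are $\Pi_0$ and $\Pi_1$. Then $|J|\le d^{-2}$. The rescaling multiplies $\|w\|_{L^1L^2}$ by $d^{-2}$ and preserves the other norms.

Let $\chi(x_1)$ be smooth, equal to $0$ for $x_1\le\frac14$ and to $1$ for $x_1\ge\frac12$. Then
$$G:=L(\chi w)=\chi(F+H)+2\partial_1(\chi'w)-\chi''w.$$
Let $P_\pm$ be the Fourier projections onto $\{\pm\xi_1>0\}$. They are bounded on $L^2$ and $L^p$. Apply Duhamel's formula forward to $P_-\chi w$ and backward to $P_+\chi w$:
$$\begin{aligned}\chi w(t)={}&P_-e^{i(t-t_0)\Delta}\chi w(t_0)-i\int_{t_0}^tP_-e^{i(t-s)\Delta}G(s)\,ds\\&+P_+e^{i(t-t_1)\Delta}\chi w(t_1)+i\int_t^{t_1}P_+e^{i(t-s)\Delta}G(s)\,ds.\end{aligned}\tag{3.1}$$
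The endpoint terms and the contribution of $\chi(F+H)$ are controlled by (2.1).

For the other terms, let $\tau\ge0$ and $j\in\{0,1\}$. At $z>0$, the convolution kernel of $P_-e^{i\tau\partial_1^2}\partial_1^j$ is a constant multiple of the oscillatory integral
$$\int_0^\infty e^{-i(zr+\tau r^2)}r^j\,dr=e^{-i\pi(j+1)/4}\int_0^\infty\exp\big(e^{-3\pi i/4}zr-\tau r^2\big)r^j\,dr.$$
Here we rotated the contour by $-\pi/4$. Thus the kernel is continuous in $\tau\ge0$ and bounded by $Cz^{-1-j}$.

Write $x=(x_1,x')$. If $g\in L^2$ is supported in $\{\frac14\le x_1\le\frac12\}$, it follows that
$$|P_-e^{i\tau\Delta}\partial_1^jg(x)|\le\frac C{x_1}\int_{1/4}^{1/2}\big|e^{i\tau\Delta_{x'}}g(y_1,\cdot)(x')\big|\,dy_1\qquad(x_1>1).$$
The $L^2(\Pi_1)$ norm is therefore at most $C\|g\|_2$.

In dimension $N-1$, the pair $(q,p)$ with $2/q=(N-1)(\frac12-\frac1p)$ is admissible, and $q>p$. Strichartz in $x'$ and Hölder in time bound the $L^p([0,d^{-2}]\times\Pi_1)$ norm by $Cd^{-1}\|g\|_2$. For $N=1$ this bound is immediate. By conjugation, the same estimates hold for $P_+$ and $\tau\le0$. Minkowski's inequality in $s$ now proves (a).

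For (b), use (3.1) on $[t_0,t_\nu]$, where $t_\nu\uparrow t_1$ and $\chi w(t_\nu)$ converges weakly. In the limit, (3.1) holds with this weak limit in place of $\chi w(t_1)$. Each term on the right has a strong limit in $L^2(\Pi_1)$ as $t\uparrow t_1$. For the terms containing $\chi'$ or $\chi''$, this follows from the kernel bound and dominated convergence. For the others it follows from (2.1). ∎

Fix $\eta\in(0,1)$ with $(6C_0\eta^{p-2})^p\le\frac12$, and put $\varepsilon_0=\eta^{p-1}$.

**Lemma 3.2.** *Let $\mathcal O=\{|x|>\frac12\}$ and let $I$ be a compact interval with $|I|\le1$. Suppose $w\in C(I;L^2(\mathcal O))\cap L^p(I\times\mathcal O)$ satisfies*
$$\sup_I\|w\|_{L^2(\mathcal O)}\le\varepsilon_0,\qquad|Lw|\le|w|^{p-1}+f^{p-1}+g\quad\text{on }I\times\mathcal O,$$
*where $f,g\ge0$. Then*
$$\int_I\int_{|x|>1}|w|^p\le C\big(1+\|f\|_{L^p}^p+\|g\|_{L^1L^2}\big).$$

*Proof.* Fix $\omega$ and put $S(a)=\int_I\int_{\Pi_a}|w|^p$. Let $\frac12\le a<a+d\le\frac34$. We can divide $I$ into at most
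$$1+\eta^{-p}\big(S(a)+\|f\|_{L^p}^p\big)+\varepsilon_0^{-1}\|g\|_{L^1L^2}+d^{-3}$$
intervals $J$, each satisfying
$$\int_J\int_{\Pi_a}(|w|^p+f^p)\le\eta^p,\qquad\|g\|_{L^1(J;L^2)}\le\varepsilon_0,\qquad|J|\le d^3.$$
On each one, Lemma 3.1(a) gives $\|w\|_{L^p(J\times\Pi_{a+d})}\le6C_0\varepsilon_0$. Summing the $p$-th powers, we get
$$S(a+d)\le\tfrac12S(a)+Cd^{-3}\big(1+\|f\|_{L^p}^p+\|g\|_{L^1L^2}\big).$$
Lemma 2.1 bounds $S(\frac34)$. Finitely many half-spaces $\Pi_{3/4}$ cover $\{|x|>1\}$. ∎

## 4. Proof of Theorem 1

### 4.1. A virial inequality with several centres

Fix a smooth, concave, nondecreasing function $\vartheta$ with $\vartheta(r)=r$ for $r\le1$ and $\vartheta(r)=2$ for $r\ge4$. Put $\phi(x)=\vartheta(|x|^2)$. Then $\nabla^2\phi\le2\,\mathrm{Id}$, and $r\mapsto\vartheta(r^2)$ is $4$-Lipschitz.

For a finite set $X\subset\mathbb R^N$ and $R>0$, put
$$\rho(x)=\operatorname{dist}(x,X),\qquad\phi_{X,R}=\vartheta(\rho^2/R^2),\qquad V(t)=\int\phi_{X,R}|u(t)|^2\in[0,2M].$$
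If $X$ is empty, then $\rho=\infty$ and $\phi_{X,R}=2$.

Suppose the points of $X$ are more than $8R$ apart. Then $\phi_{X,R}$ is smooth. The matrix $\Gamma=2\,\mathrm{Id}-R^2\nabla^2\phi_{X,R}$ is nonnegative, vanishes on $\{\rho\le R\}$, and equals $2\,\mathrm{Id}$ on $\{\rho\ge2R\}$. If $b=0$, or if $X=\{0\}$, then (2.2) and (2.3) give
$$\Big|R^2V''-16E+4\int\Gamma[\nabla u]\Big|\le C_1\int_{\rho>R}|u|^p+\frac{CM}{R^2}.\tag{4.1}$$
For $b=0$ we take $C_1=\frac4{N+2}\|2N-\Delta\phi\|_\infty$.

Let $\varepsilon=\varepsilon(N)\in(0,\varepsilon_0]$ be a small constant, fixed in the next proof. We call $(X,R)$ **adapted** to $f\in L^2$ if the points of $X$ are more than $8R$ apart and
$$\int_{B(z,4R)\cap\{\rho>R/2\}}|f|^2\le\varepsilon^2\qquad\text{for every }z\in\mathbb R^N.$$

**Lemma 4.1.** *Let $I$ be compact, and let $u\in C(I;L^2\cap L^p\cap H^1_{\rm loc})$ solve the equation in (1.1), with mass $M$.*

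*(a) Let $b=0$, and let $(X,R)$ be adapted to $u(t)$ for all $t\in I$. Let $B$ be $\mathbb R^N$ or a ball containing all $B(y,4R)$, $y\in X$. Let $B^+$ be its $R$-neighbourhood. Then*
$$C_1\int_I\int_{B\cap\{\rho>R\}}|u|^p\le\int_I\int_{B^+\cap\{\rho>2R\}}|\nabla u|^2+C(M+\#X)\Big(1+\frac{|I|}{R^2}\Big).$$

*(b) If $b>0$, then $\int_I\int_{|x|>R}|u|^p\le C(N,b,M)(1+|I|/R^2)$ for every $R>0$.*

*Proof.* By scaling and subdivision, assume $R=1$ and $|I|\le1$.

(a) Put $\mathcal K(t)=\int_{B^+\cap\{\rho>2\}}|\nabla u|^2$. On cubes $Q$ of diameter $\frac12$, the Gagliardo–Nirenberg inequality reads $\int_Q|u|^p\le C\|u\|_{L^2(Q)}^{4/N}\|u\|_{H^1(Q)}^2$. Summing over the cubes of a grid that meet $B\cap\{\rho\ge3\}$ gives
$$\int_{B\cap\{\rho\ge3\}}|u|^p\le C\varepsilon^{4/N}(\mathcal K+M).\tag{4.2}$$

For $y\in X$, let $\zeta$ be a cutoff equal to $1$ on $B(y,3)$ and supported in $B(y,4)$. Put $A_y=B(y,4)\setminus B(y,3)$. Apply Lemma 3.2, centred at $y$, with
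$$w=\zeta u,\qquad f=|u|\mathbf 1_{A_y},\qquad g=C(|u|+|\nabla u|)\mathbf 1_{A_y}.$$
For any $\kappa>0$, this and Young's inequality give
$$\int_I\int_{1<|x-y|<3}|u|^p\le C_\kappa+C\int_I\int_{A_y}|u|^p+\kappa\int_I\|u\|_{H^1(A_y)}^2.$$
The sets $A_y$ are disjoint subsets of $B\cap\{\rho\ge3\}$. Sum over $y$, use (4.2), and choose $\kappa$ and $\varepsilon$ small depending only on $N$.

(b) We may assume $M>0$. Put $w=\varepsilon_0M^{-1/2}u$. Since $\alpha<p-2$, we have $|Lw|\le|w|^{p-1}+C(N,b,M)|w|$ for $|x|>\frac12$. Apply Lemma 3.2. ∎

Integrating (4.1) and using Lemma 4.1 gives the following inequality.

**Proposition 4.2.** *Let $u$ be an $H^1$ solution on $[t_1,t_2]$. Assume either that $b=0$ and $(X,R)$ is adapted to $u(t)$ throughout, or that $b>0$ and $X=\{0\}$. Then*
$$R^2\big(V'(t_2)-V'(t_1)\big)+\int_{t_1}^{t_2}\!\int_{\rho>2R}|\nabla u|^2\le16E(t_2-t_1)+D\Big(1+\frac{t_2-t_1}{R^2}\Big).$$
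*Here $D\ge1$, with $D=C(1+M+\#X)$ if $b=0$, and $D=D(N,b,M)$ if $b>0$.*

### 4.2. Choosing the centres and the scale

Put $\sigma=\varepsilon^2/48$ and $\Lambda=12+32M/\sigma$. Given $r>0$, let $R_k=r\Lambda^k$ for integers $k\ge0$. For $\|f\|_2^2=M$, define
$$\mathcal C(f;X,k)=\int\phi_{X,R_k}|f|^2+\sigma(k+4\#X),\qquad\mathcal C_*(f)=\inf_{X,k}\mathcal C(f;X,k).$$
The infimum runs over all finite sets $X$, separated or not. Taking $X=\emptyset$ and $k=0$ shows that $\mathcal C_*(f)\le2M$.

**Lemma 4.3.** *If $\mathcal C(f;X,k)\le\mathcal C_*(f)+\sigma$, then $(X,R_k)$ is adapted to $f$.*

*Proof.* Suppose two points of $X$ are at distance at most $8R_k$. Delete one of them to get $X'$. Then
$$\frac{\operatorname{dist}(x,X')}{R_{k+1}}\le\frac{\operatorname{dist}(x,X)}{R_k}+\frac8\Lambda,$$
so $\phi_{X',R_{k+1}}\le\phi_{X,R_k}+32/\Lambda$. Passing to $(X',k+1)$ changes the cost by at most $32M/\Lambda+\sigma-4\sigma\le-2\sigma$. This contradicts the hypothesis.

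Next, let $z\in\mathbb R^N$ and pass to $(X\cup\{z\},k+1)$. The penalty increases by at most $5\sigma$, and the weight does not increase anywhere. On $U=B(z,4R_k)\cap\{\rho>R_k/2\}$, the old weight is at least $\frac14$ and the new one is at most $16/\Lambda^2\le\frac18$. Hence $-\sigma\le5\sigma-\frac18\int_U|f|^2$, that is, $\int_U|f|^2\le\varepsilon^2$. ∎

### 4.3. The lifespan bound for $b=0$

Let $E<0$ and $K=1+2M/\sigma$. Let $D$ be the constant of Proposition 4.2 for $\#X\le K$. Set
$$r^2=\frac{D^2}{\sigma|E|},\qquad\gamma=\frac{|E|}{r^2\Lambda^{2K}},\qquad T_0=\sqrt{\frac{\sigma K}\gamma}=\frac{D\sqrt K\Lambda^K}{|E|},\qquad T=T_0+\frac D{|E|}.$$
We claim that $T_++T_-\le2T$. This gives the stated bound, because $K$, $D$ and $\Lambda$ are at most $C(1+M)$.

Otherwise, after a time translation, $u$ exists on $[-T,T]$. Let
$$\mu=\inf_{|t|\le T}\big(\mathcal C_*(u(t))+\gamma t^2\big)\le2M.$$
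Choose $(X,k)$ so that the continuous function
$$\mathcal F(t)=\mathcal C(u(t);X,k)+\gamma t^2$$
has minimum $\mathcal F(t_0)\le\mu+\sigma/2$ on $[-T,T]$. Since $\mathcal F(t_0)\le\sigma K$, we have $k+4\#X\le K$ and $|t_0|\le T_0$. With $R=R_k$, it follows that
$$D/R^2\le|E|,\qquad\gamma R^2\le|E|.$$

Whenever
$$\mathcal F(t)\le\mathcal F(t_0)+\sigma/2,\tag{4.3}$$
the definition of $\mu$ gives $\mathcal C(u(t);X,k)\le\mathcal C_*(u(t))+\sigma$. By Lemma 4.3, $(X,R)$ is then adapted to $u(t)$. This applies at $t_0$, so $X$ is separated and $\mathcal F$ is $C^2$. As $t_0$ is an interior minimum, $\mathcal F'(t_0)=0$.

Let $0\le\tau\le D/|E|$, and suppose (4.3) holds on $[t_0,t_0+\tau]$. Proposition 4.2 gives
$$R^2\mathcal F'(t_0+\tau)\le D+\big(-16|E|+D/R^2+2\gamma R^2\big)\tau\le D-4|E|\tau.$$
Integrating, we obtain
$$R^2\big(\mathcal F(t_0+\tau)-\mathcal F(t_0)\big)\le D\tau-2|E|\tau^2\le\frac{D^2}{8|E|}\le\frac{\sigma R^2}8.\tag{4.4}$$
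This strictly improves (4.3). By continuity, (4.4) therefore holds up to $\tau=D/|E|$. At that time $D\tau-2|E|\tau^2<0$, which contradicts the minimality of $\mathcal F(t_0)$.

### 4.4. The lifespan bound for $b>0$

Take $X=\{0\}$ and $R^2=D/|E|$. If $u$ exists on $[-T,T]$, Proposition 4.2 gives $R^2(V'(t)-V'(-t))\le D-30|E|t$ for $0\le t\le T$. Integrate and use $0\le V\le2M$ to get
$$15(|E|T)^2\le D|E|T+4MD.$$
This bounds $|E|T$ and completes the proof of Theorem 1. ∎

## 5. Global solutions: the exterior region

From now on $T_+=\infty$, so $E\ge0$. Constants may depend on $u$. Put $\phi_R(x)=R^2\phi(x/R)$ and $z_R(t)=\int\phi_R|u(t)|^2$. Define
$$A_0=\sqrt{32E}/\varepsilon\quad(b=0),\qquad A_0=0\quad(b>0),\qquad a_0=8A_0.$$

**Step 1: averaged bounds.** Fix $A>A_0$ and let $R=AT$, with $T\to\infty$. Dominated convergence gives $z_R(0)=o(T^2)$ and $z_R'(0)=o(T)$. As long as Proposition 4.2 applies with $X=\{0\}$, integrating it gives
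$$z_R(t)+\int_0^t(t-\tau)\int_{|x|>2R}|\nabla u|^2\,dx\,d\tau\le8ET^2+o(T^2),\qquad0\le t\le T.\tag{5.1}$$
For $b>0$ it always applies.

For $b=0$ it applies while $z_R\le\varepsilon^2R^2/4$, since the mass in $\{|x|>R/2\}$ is then at most $\varepsilon^2$. Now $8E<\varepsilon^2A^2/4$. So for large $T$, continuity shows that this condition and (5.1) hold on all of $[0,T]$.

Taking $t=T$, we obtain for all large $T$
$$\int_{T/4}^{T/2}\int_{|x|>8A\tau}|\nabla u|^2\,dx\,d\tau\le CT,\tag{5.2}$$
and, when $b=0$,
$$\int_{|x|>AT/2}|u(T)|^2\le\varepsilon^2.\tag{5.3}$$

**Step 2: pseudoconformal variables.** For $t\ge1$ put $s=-1/t$ and $y=x/t$. Define $\mathcal T$ by
$$f(t,x)=t^{-N/2}e^{i|x|^2/(4t)}(\mathcal Tf)(s,y).$$
This map preserves spatial $L^2$ norms and space-time $L^p$ norms, and $L\mathcal Tf=t^2\mathcal TLf$. Let
$$v=\mathcal Tu,\qquad W=\mathcal T\nabla u=\tfrac i2yv+|s|\nabla v.$$
Then $v\in C([-1,0);L^2\cap L^p\cap H^1_{\rm loc})$ solves the equation in (1.1). The local conservation laws transfer to $v$, so the virial identities hold for $v$ with weights that are constant outside a compact set.

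Write $\mathcal O_a=\{|y|>a\}$. For every $a>a_0$,
$$v\in L^p([-1,0)\times\mathcal O_a).\tag{5.4}$$
For $b=0$ this follows from (5.3) and the rescaled Lemma 3.2. For $b>0$ it follows from Lemma 4.1(b). Both are applied on compact time intervals, with bounds independent of the right endpoint.

Since $ds=dt/t^2$, (5.2) gives, for every $a>a_0$,
$$W\in L^2([-1,0);L^2(\mathcal O_a)),\qquad\liminf_{s\uparrow0}\|W(s)\|_{L^2(\mathcal O_a)}<\infty.\tag{5.5}$$

**Step 3: strong limits.** We claim that there is a function $v^*$ such that, for every $a>a_0$,
$$v(s)\to v^*,\qquad W(s)\to\tfrac i2yv^*\qquad\text{in }L^2(\mathcal O_a)\text{ as }s\uparrow0.\tag{5.6}$$

Fix a direction $\omega$ and numbers $a_0<a'<a_1<a_2\le a_1+1$. For small $h\in\mathbb R^N\setminus\{0\}$, let
$$W_h=\mathcal T\Big(\frac{u(t,x+h)-u(t,x)}{|h|}\Big),\qquad v_h(s,y)=v(s,y+|s|h).$$
The function $W_h$ belongs to $L^p$ on compact time intervals, and $\|W_h(s)\|_{L^2(\Pi_{a_1})}\le\|W(s)\|_{L^2(\mathcal O_{a'})}$. On $\Pi_{a_1}$, uniformly in $h$,
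$$|LW_h|\le C\big(1+|v|^{p-2}+|v_h|^{p-2}\big)\big(|W_h|+|v|\big).\tag{5.7}$$

By (5.5), choose $s_\nu\uparrow0$ along which $\|W\|_{L^2(\mathcal O_{a'})}$ is bounded. For $J=[s_0,s_\nu]$, put
$$S(a)=\|W_h\|_{L^\infty(J;L^2(\Pi_a))}+\|W_h\|_{L^p(J\times\Pi_a)}.$$
Lemma 3.1(a), Hölder's inequality, (5.4) and (5.5) give
$$S(a+d)\le C\|v\|_{L^p([s_0,0)\times\mathcal O_{a'})}^{p-2}S(a)+K'd^{-3}\qquad(a_1\le a<a+d\le a_2).$$
Here $C$ is independent of $s_0,\nu,h$, and $K'$ is independent of $\nu,h$. Choose $s_0$ so close to $0$ that the coefficient of $S(a)$ is at most $\frac12$. Lemma 2.1 then bounds $S(a_2)$ uniformly in $\nu$ and $h$.

Let $h\to0$ along the coordinate axes, and then let $\nu\to\infty$. We find that $W\in L^\infty L^2\cap L^p$ on $[s_0,0)\times\Pi_{a_2}$. The inequality (5.7) also holds with $W,v$ in place of $W_h,v_h$. Thus $Lv$ and $LW$ belong to $L^{p'}+L^1L^2$ on this set.

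By Lemma 3.1(b), $v$ and $W$ converge in $L^2(\Pi_a)$ for every $a>a_0$ and every $\omega$. A finite covering gives convergence in each $L^2(\mathcal O_a)$. Finally, $|s|\nabla v\to0$ in distributions, which identifies the limit of $W$. This proves (5.6).

**Step 4: the limiting virial identity.** Fix $A>a_0$ and put $\psi_A=|y|^2-\phi_A$, which vanishes on $B_A$. We claim that
$$\lim_{s\uparrow0}\int\phi_A|v(s)|^2=8E-\int_{\mathcal O_A}\psi_A|v^*|^2.\tag{5.8}$$

At $s=-1/T$, the integral on the left equals $T^{-2}z_{AT}(T)$. Integrate (4.1) twice on $[0,T]$, with $X=\{0\}$ and $R=AT$. By (5.4), $\int_0^\infty\int_{|x|>At}|u|^p<\infty$, so the error terms contribute $O(T)$ to $z_{AT}(T)$. Hence
$$T^{-2}z_{AT}(T)=8E-4\int_0^1(1-\tau)\int\nabla^2\psi_A(x/T)[\nabla u(\tau T,x)]\,dx\,d\tau+o(1).$$
The inner integral is supported in $|x|\ge AT\ge A\tau T$. By (5.6), it is bounded uniformly in $\tau$ and $T$. For fixed $\tau>0$ it converges to $\frac14\int\nabla^2\psi_A(\tau y)[y]\,|v^*|^2\,dy$. Dominated convergence and Taylor's formula
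$$\int_0^1(1-\tau)\nabla^2\psi_A(\tau y)[y]\,d\tau=\psi_A(y)$$
give (5.8).

## 6. Global solutions: the interior region for $b=0$

In this section $b=0$. Call $y_0\in\mathbb R^N$ **regular** if there are a ball $B$ centred at $y_0$ and a time $s_0\in[-1,0)$ such that
$$\sup_{s_0\le s<0}\|v(s)\|_{L^2(B)}\le\varepsilon_0,\qquad\int_{s_0}^0|s|\int_B|\nabla v|^2\,dy\,ds<\infty.\tag{6.1}$$

**Lemma 6.1.** *At most $M/(2\sigma)$ points are not regular.*

*Proof.* **Step 1: exterior annuli.** We first show that
$$\int_{-1}^0|s|\int_U|\nabla v|^2\,dy\,ds<\infty\qquad\text{for every compact }U\subset\mathcal O_{a_0}.\tag{6.2}$$
This is a propagation estimate of Graf's type [7].

Choose $a_0<a<a'$ with $U\subset\{a<|y|<a'\}$. Let $\psi$ be smooth and radial, with $\psi=0$ on $B_a$. Require its second radial derivative to be positive on $(a,a')$ and zero beyond $a'$. Then $\nabla^2\psi$ is nonnegative everywhere and positive definite on $U$. For large $|y|$, the function $\psi-y\cdot\nabla\psi$ is constant and $(\nabla^2\psi)y=0$.

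With all weights evaluated at $y=x/t$, set
$$\Phi(t)=\int(\psi-y\cdot\nabla\psi)|u|^2\,dx+2\operatorname{Im}\int\bar u\,\nabla\psi\cdot\nabla u\,dx.$$
By (5.6), $\Phi$ is bounded on $[1,\infty)$. The virial identities, with the time derivatives of the weights included, give
$$\Phi'=\frac4t\int\nabla^2\psi\big[\nabla u-\tfrac i2yu\big]-\frac1{t^3}\int\Delta^2\psi\,|u|^2-\frac4{(N+2)t}\int\Delta\psi\,|u|^p.$$
The last two terms are integrable on $[1,\infty)$, by mass conservation and (5.4). Hence so is the first. Since $\mathcal T(\nabla u-\frac i2yu)=|s|\nabla v$ and $dt/t=ds/|s|$, this proves (6.2).

**Step 2: selection.** Fix $r>0$ in the definition of $\mathcal C$, and let $\mu=\liminf_{s\uparrow0}\mathcal C_*(v(s))\le2M$. Choose $s_\nu\uparrow0$ and $(X_\nu,k_\nu)$ with $\mathcal C(v(s_\nu);X_\nu,k_\nu)\to\mu$.

Along a subsequence, $k_\nu=k$ and $\#X_\nu$ are constant, and each point of $X_\nu$ converges or tends to infinity. Let $X$ be the set of finite limits and $R=R_k$. Then $\phi_{X_\nu,R}\to\phi_{X,R}$ locally uniformly. The measures $|v(s)|^2dy$ are tight by (5.6). Therefore $\mathcal F(s)=\mathcal C(v(s);X,k)$ satisfies
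$$\liminf_{s\uparrow0}\mathcal F(s)=\mu,\qquad\text{and so}\qquad k+4\#X\le2M/\sigma.$$
By Lemma 4.3, for $s$ near $0$, the pair $(X,R)$ is adapted to $v(s)$ whenever $\mathcal F(s)\le\mu+\sigma/2$. In particular, $X$ is separated.

**Step 3: the pair stays adapted.** Choose $A>\max\{a_0,R\}$ so that $B_A$ contains all $B(y,4R)$, $y\in X$. The weight $\Psi=\phi_A-R^2\phi_{X,R}$ is constant outside $B_{2A}$, and its Hessian equals $\Gamma$ on $B_A$. Put
$$\mathcal K(s)=\int_{B_A\cap\{\rho>2R\}}|\nabla v|^2,\qquad q(s)=1+\int_{A\le|y|\le2A}(|\nabla v|^2+|v|^p).$$
By (5.4) and (6.2), $\int_{-1}^0|s|q(s)\,ds<\infty$. By (2.3),
$$\frac{d^2}{ds^2}\int\Psi|v|^2\ge8\mathcal K-C_1\int_{B_A\cap\{\rho>R\}}|v|^p-Cq.$$
For a sufficiently large constant $C_2$, define
$$Y(s)=\int\Psi|v(s)|^2+C_2\int_{-1}^s(s-\tau)q(\tau)\,d\tau.$$
On any interval $[\tau_1,\tau_2]$ on which $(X,R)$ is adapted, Lemma 4.1(a) with $B=B_A$ gives
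$$Y'(\tau_2)-Y'(\tau_1)\ge\int_{\tau_1}^{\tau_2}\mathcal K-C,\tag{6.3}$$
with $C$ independent of the interval. The function $Y$ is bounded. By (5.8), $Y+R^2\mathcal F$ has a limit as $s\uparrow0$.

Suppose $\mathcal F>\mu+\sigma/2$ at times arbitrarily close to $0$. Then there are $s'<s''<s'''$ arbitrarily close to $0$ such that $\mathcal F\le\mu+\sigma/2$ on $[s',s''']$, with equality at both endpoints, and $\mathcal F(s'')\le\mu+\sigma/4$.

For such times close enough to $0$, $Y(s'')$ exceeds both $Y(s')$ and $Y(s''')$ by at least $R^2\sigma/8$. The mean value theorem gives $\tau_1<\tau_2$ in $[s',s''']$ with
$$Y'(\tau_1)\ge\frac{R^2\sigma}{8|s'|},\qquad Y'(\tau_2)<0.$$
This contradicts (6.3) when $|s'|$ is small.

Thus $(X,R)$ is adapted on some interval $[s_0,0)$. Take $\tau_1=s_0$ in (6.3) and integrate in $\tau_2$. Since $Y$ is bounded, we get $\int_{s_0}^0|s|\mathcal K(s)\,ds<\infty$. Together with (6.2), this shows that every $y_0$ with $\rho(y_0)>3R$ is regular, with $B=B(y_0,R)$.

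The nonregular points are therefore covered by at most $M/(2\sigma)$ closed balls of radius $3r\Lambda^{2M/\sigma}$. Since $r>0$ is arbitrary, the lemma follows. ∎

**Lemma 6.2.** *Every regular point has a neighbourhood $U$ such that $v\in L^p([-1,0)\times U)$ and $v(s)$ converges in $L^2(U)$ as $s\uparrow0$.*

*Proof.* After translating, rescaling and shortening the time interval, (6.1) holds with $B=B_1$ and $|s_0|\le1$. Let $\frac14\le a<a+d\le1$. Take a cutoff $0\le\zeta\le1$ equal to $1$ on $B_a$, supported in $B_{a+d}$, with $|\nabla^j\zeta|\le Cd^{-j}$ for $j=1,2$. Then
$$L(\zeta v)=-\zeta|v|^{p-2}v+H,\qquad H=2\operatorname{div}(v\nabla\zeta)-v\Delta\zeta.$$
By (6.1), $\int_{s_0}^0|s|\,\|H\|_2^2\,ds\le Cd^{-4}$.

For $J=[s_1,s_2]\subset[s_0,0)$ and $s\in J$, let $Z_J(s)=\int_s^{s_2}e^{i(s-\tau)\Delta}H(\tau)\,d\tau$. We claim that
$$\|Z_J\|_{L^p(J\times B_1)}^p+\|Z_J\|_{L^\infty(J;L^2(B_1))}^p\le Cd^{-2(p-2)}\int_J|\tau|\,\|H\|_2^2\,d\tau.\tag{6.4}$$

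For $j\ge0$, let $I_j=J\cap[-2^{-j},-2^{-j-1})$ and $\beta_j=\|H\|_{L^1(I_j;L^2)}$. By Cauchy–Schwarz,
$$\sum_j\beta_j^2\le\int_J|\tau|\,\|H\|_2^2\,d\tau\le Cd^{-4}.$$
Consider the contribution of $\tau\in I_j$ to the two norms of $Z_J$ on $I_k\times B_1$. It vanishes for $j<k$. For $j\ge k$ it is at most $C\beta_j$, by Strichartz.

It is also at most $Cd^{-2}2^{k-j}$. For $j=k,k+1$ this follows from $\beta_j\le Cd^{-2}$. For $j\ge k+2$ we have $|s-\tau|\ge2^{-k-2}$. The bound then follows from the divergence form of $H$, Strichartz, and the identity
$$2i\theta\,e^{i\theta\Delta}\partial_lg=e^{i\theta\Delta}(y_lg)-y_le^{i\theta\Delta}g.$$
So the contribution is at most $C\beta_j^{2/p}(d^{-2}2^{k-j})^{1-2/p}$. Young's convolution inequality in $\ell^p$ proves (6.4).

Now fix $s_*\in(s_0,0)$ and put $S(a)=\int_{s_0}^{s_*}\int_{B_a}|v|^p$. Divide $[s_0,s_*]$ into at most $1+\eta^{-p}S(a+d)$ intervals $J$ with $\|v\|_{L^p(J\times B_{a+d})}\le\eta$. Duhamel's formula from the right endpoint of $J$ and (2.1) give
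$$\|v\|_{L^p(J\times B_a)}\le2C_0\varepsilon_0+\|Z_J\|_{L^p(J\times B_1)}.$$
Sum the $p$-th powers and use (6.4) and the choice of $\eta$. This yields
$$S(a)\le\tfrac12S(a+d)+Cd^{-2p}.$$
Lemma 2.1, applied to $a\mapsto S(1-a)$, bounds $S(\frac12)$ independently of $s_*$. This is the $L^p$ assertion.

Finally, take $a=d=\frac14$. The $L^p$ bound, (2.1) and (6.4) give
$$\sup_{s<s'<0}\big\|\zeta v(s)-e^{i(s-s')\Delta}\zeta v(s')\big\|_{L^2(B_1)}\to0\qquad(s\uparrow0).$$
Let $s'\uparrow0$ along a sequence for which $\zeta v(s')\rightharpoonup g$ in $L^2$. Weak lower semicontinuity gives $\|\zeta v(s)-e^{is\Delta}g\|_{L^2(B_1)}\to0$. Hence $v(s)\to g$ in $L^2(B_{1/4})$. ∎

## 7. Proof of Theorem 2

Let $\Sigma=\{c_1,\dots,c_n\}$ be the set of nonregular points if $b=0$, and let $\Sigma=\{0\}$ if $b>0$. By (5.6) and Lemmas 6.1 and 6.2, $v(s)$ converges in $L^2$ outside every neighbourhood of $\Sigma$. Call the limit $v^*$. Mass conservation gives $v^*\in L^2(\mathbb R^N)$ and $v(s)\rightharpoonup v^*$ in $L^2(\mathbb R^N)$.

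The mass near each $c_j$ also converges. For $b>0$ this follows from mass conservation. For $b=0$, let $\zeta_j\in C_c^\infty$ be nonnegative, equal to $1$ near $c_j$, and zero near the other points of $\Sigma$. Put $Z(s)=\int\zeta_j|v(s)|^2$. The derivatives of $\zeta_j$ are supported in a compact set of regular points. So (2.3), (6.1) and Lemma 6.2 give $\int_{-1}^0|s|\,|Z''(s)|\,ds<\infty$. By Taylor's formula, $Z$ has a limit at $0$.

Consequently there are $m_j\ge0$ such that, for every bounded continuous $\varphi$,
$$\int\varphi|v(s)-v^*|^2\to\sum_jm_j\varphi(c_j),\qquad\int\varphi|v(s)|^2\to\int\varphi|v^*|^2+\sum_jm_j\varphi(c_j).\tag{7.1}$$
Discard the points with $m_j=0$. Take $\varphi=\phi_A$ with $A$ large and compare with (5.8). This gives
$$8E=\int|y|^2|v^*|^2+\sum_jm_j|c_j|^2.\tag{7.2}$$

With the unitary Fourier transform, the explicit formula for the free propagator shows that, for every $f\in L^2$,
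$$\mathcal T(e^{it\Delta}f)\to(2i)^{-N/2}\hat f(\cdot/2)\quad\text{in }L^2\text{ as }t\to\infty.$$
Define $u_+$ by $v^*(y)=(2i)^{-N/2}\hat u_+(y/2)$. Then $\int|y|^2|v^*|^2=4\|\nabla u_+\|_2^2$. Thus (7.2) shows that $u_+\in H^1$ and proves (1.3). The first limit in (7.1) gives (1.2). For $b=0$, Lemma 6.1 gives $n\le C_NM$.

Finally, $\mathcal T(\nabla e^{it\Delta}u_+)\to\frac i2yv^*$ in $L^2$. For $b>0$ we have $a_0=0$, so (5.6) gives convergence in $H^1(|x|>\delta t)$ for every $\delta>0$. ∎
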